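# ON THE RATIONALIZATION OF INVERTIBLE $K(n)$-LOCAL SPECTRA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which invertible $K(n)$-local spectra have nonzero rational homotopy, at all heights $n\geq2$ and all primes $p$ with $(n,p)\neq(2,2)$. Up to suspensions and exotic twists there are exactly two: the sphere and its Brown–Comenetz dual $I_n$. For every other tensor power of $I_n$, a single power of $p$ annihilates the homotopy groups in all degrees. The proof moves invertible Morava modules from the Lubin–Tate tower to the Drinfeld tower and bounds their cohomology uniformly over the Bruhat–Tits building.

## 1. Introduction

The invertible spectra are the spheres, and Serre's theorem identifies the one degree in which their homotopy groups are not torsion. After localization at a Morava $K$-theory $K(n)$, the invertible objects form a much larger group $\mathrm{Pic}_n$. In the early 1990s Hopkins proposed to grade $K(n)$-local homotopy groups by $\mathrm{Pic}_n$, and to study them as functions of a $p$-adic variable [Str92, HMS94]. The analogue of Serre's problem is to determine the $X\in\mathrm{Pic}_n$ for which $\pi_*X$ is not torsion.

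At height one the answer follows from the calculation of the image of $J$. At height two and $p\geq5$ one can work from Shimomura's calculations. In this way Hovey and Strickland found that Picard-graded homotopy groups need not be finitely generated [HS99, Theorem 15.1]. No comparable calculation exists for $n\geq3$.

The general results concern integer degrees. Barthel, Schlank, Stapleton, and Weinstein computed $\mathbb Q\otimes\pi_*L_{K(n)}S^0$ [BSSW25], and these homotopy groups have since been shown to be finitely generated [Ope26]. Ragimov extended the rational calculation to the $K(n)$-local cohomotopy of $\pi$-finite spaces [Rag26]. On the other hand, the algebraic Picard group has rank two over $\mathbb Z_p$ [BSSW24], so the integer degrees form a very small part of it.

Let $I_n\in\mathrm{Pic}_n$ be the Brown–Comenetz dual of the $n$th monochromatic layer of the sphere. Call $P\in\mathrm{Pic}_n$ *exotic* if its Morava module is that of the sphere; we allow $P$ to be the unit.

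**Theorem A.** *Let $n\geq2$ and $(n,p)\neq(2,2)$, and let $X\in\mathrm{Pic}_n$. Then $\mathbb Q\otimes\pi_*X\neq0$ if and only if*
$$X\simeq\Sigma^kP\qquad\text{or}\qquad X\simeq\Sigma^kI_n\otimes P$$
*for an integer $k$ and an exotic $P$. In all other cases, each homotopy group of $X$ is killed by a power of $p$.*

When $2p-2>\max\{n^2-1,2n\}$, the unit is the only exotic element [BSSW24, §2.2]. At such primes the theorem singles out the suspensions of $L_{K(n)}S^0$ and of $I_n$.

There is a homomorphism $s\colon\mathrm{Pic}_n\to\mathbb Z_p$, which we call the *weight*, that vanishes on suspensions of the sphere and takes the value $1$ on $I_n$. Away from two weights we obtain a bound in all degrees at once.

**Theorem B.** *Let $n\geq2$ and $(n,p)\neq(2,2)$. If $X\in\mathrm{Pic}_n$ has weight $s\neq0,1$, then $\pi_*X$ is killed by a power of $p$ depending only on $n$, $p$, and $s$. This applies to $X=I_n^{\otimes k}$ for every integer $k\neq0,1$.*

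Both results come from a statement about the action of the Morava stabilizer group $\mathbb G_n$ on the Lubin–Tate ring $A$. In Section 2.1 we recall the equivariant line bundles $L(\kappa,\psi)$. They are products of a $p$-adic power $\omega^\kappa$ of the module of invariant differentials with a character $\psi$ of the determinant. Among them are $A$ and the module $\Omega^{n-1}$ of top differential forms.

**Theorem C.** *Let $n\geq2$, let $p$ be any prime, and let $\psi$ have weight $s$.*

1. *If $s\neq0,1$, one power of $p$ kills $H^*_{\mathrm{cts}}(\mathbb G_n,L(\kappa,\psi))$ for all $\kappa$.*
2. *If $L=L(\kappa,\psi)$ is isomorphic to neither $A$ nor $\Omega^{n-1}$, then $H^*_{\mathrm{cts}}(\mathbb G_n,L)$ is killed by a power of $p$.*
3. *The groups $H^0_{\mathrm{cts}}(\mathbb G_n,A)$ and $H^{n-1}_{\mathrm{cts}}(\mathbb G_n,\Omega^{n-1})$ are not torsion.*

The classical argument using the center of $\mathbb G_n$ handles modules with nontrivial central character. It says nothing about the uncountably many $p$-adic powers of $\Omega^{n-1}$, and its bounds are not uniform in $\kappa$.

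Our starting point is the main idea of [BSSW25]. The isomorphism between the two towers trades the action of $\mathbb G_n$ on Lubin–Tate space for that of $\mathrm{GL}_n(\mathbb Z_p)$ on Drinfeld's space $\mathcal H$, at the cost of bounded torsion. In [BSSW25] the Drinfeld side is then computed from the acyclicity of the structure sheaf on a formal model. Our line bundles require a different argument, which is local on the building. Near each point we reduce the cohomology to a de Rham complex in one variable, with bounds that survive as the point moves to infinity.

Several ingredients have precedents. Equivariant line bundles on the Drinfeld half plane are studied in [AW23, Lin25], and the de Rham cohomology of the tame covering of $\mathcal H$ in [Jun]. Lemma 3.3.1 is a quantitative form of Lazard's comparison theorem [Laz65]; compare [HKN11]. Lemma 5.2.1 uses the homotopy argument of Monsky and Washnitzer [MW68].

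We do not compute the dimension of $\mathbb Q\otimes\pi_*I_n$, and our exponents are not explicit. When $(n,p)=(2,2)$ there are invertible Morava modules not of the form $L(\kappa,\psi)$, and we do not treat those.

**Outline of the document.** Section 2 deduces Theorems A and B from Theorem C. Section 3 assembles the geometric and cohomological tools and ends with an overview of the argument. Section 4 describes our line bundles on $\mathcal H$, and Section 5 bounds their cohomology. Theorem C is proved in Section 6.

## 2. Chromatic homotopy theory

### 2.1. Invertible Morava modules

Throughout, $n\geq2$, group cohomology is continuous, and $v$ is the $p$-adic valuation. Let $W=W(\overline{\mathbb F}_p)$, and let $E$ be the Morava $E$-theory of the height $n$ Honda formal group over $\overline{\mathbb F}_p$. Put $A=\pi_0E$ and $\omega=\pi_2E$. We have $\mathbb G_n=G\rtimes\hat{\mathbb Z}$, where $G=\mathcal O_D^\times$ and $D$ is the division algebra over $\mathbb Q_p$ of invariant $1/n$.

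Choose a generator $u$ of $\omega$ fixed by $\hat{\mathbb Z}$, and write $gu=c_gu$. Each $c_g$ lies in $\mu_{p^n-1}\cdot(1+\mathfrak m_A)$. It can therefore be raised to any power
$$\kappa\in\mathcal Z:=\varprojlim_k\mathbb Z/(p^n-1)p^k=\mathbb Z_p\times\mathbb Z/(p^n-1).$$
We write $\kappa_p$ for the first component of $\kappa$.

Let $\delta\colon\mathbb G_n\to\mathbb Z_p^\times$ be trivial on $\hat{\mathbb Z}$ and equal to $\mathrm{Nrd}^{\pm1}$ on $G$. We fix the sign by requiring $\delta(g)=c_g^{-n}$ for $g$ in the center $\mathbb Z_p^\times$ of $G$. For $\kappa\in\mathcal Z$ and a continuous character $\psi\colon\mathbb Z_p^\times\to\mathbb Z_p^\times$, define
$$L(\kappa,\psi)=A\,e_L,\qquad g\,e_L=c_g^\kappa\,\psi(\delta(g))\,e_L.$$
The *weight* of $\psi$ is the unique $s\in\mathbb Z_p$ with $\psi(\zeta)=\zeta^s$ for $\zeta\in1+p^3\mathbb Z_p$. There are finitely many characters of each weight.

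We use two known results.

* If $(n,p)\neq(2,2)$, every invertible $A$-module with a continuous semilinear $\mathbb G_n$-action is isomorphic to some $L(\kappa,\psi)$. The group of such modules has rank two over $\mathbb Z_p$ [BSSW24, Theorems C and D].
* There is an isomorphism $\Omega^{n-1}:=\Omega^{n-1}_{A/W}\cong L(n,\mathrm{id})$, and the Morava module of $I_n$ is a shift of $\Omega^{n-1}\otimes_AE_*$ [HG94, Str00].

By the first result, the weight depends only on the isomorphism class of $L(\kappa,\psi)$. For $X\in\mathrm{Pic}_n$, we define $s(X)$ to be the weight of any nonzero component of the completed homology $E_*X$.

**Lemma 2.1.1.** *If $\kappa_p\neq ns$, then $H^*(G,L(\kappa,\psi))$ is killed by $p^{3+v(\kappa_p-ns)}$.*

*Proof.* The central element $g$ with $c_g=1+p^3$ acts on the module by the scalar $(1+p^3)^{\kappa_p-ns}$. It acts trivially on cohomology. □

### 2.2. The proof of Theorems A and B assuming Theorem C

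For $X\in\mathrm{Pic}_n$ there is a strongly convergent spectral sequence
$$H^i(\mathbb G_n,E_tX)\Longrightarrow\pi_{t-i}X.$$
It has a horizontal vanishing line on a finite page, independent of $X$ [BSSW24, §2.2]. After suspending $X$, we may assume that $E_*X$ is even, with $E_{2k}X=L(\kappa+k,\psi)$. Theorem B now follows from Theorem C(1).

If no $E_{2k}X$ is isomorphic to $A$ or $\Omega^{n-1}$, Theorem C(2) shows that each homotopy group of $X$ is killed by a power of $p$.

Otherwise, $X$ has one of the two forms in Theorem A. In that case exactly one $k$ satisfies $\kappa_p+k=ns$. The rationalized spectral sequence is concentrated in the corresponding row, which is nonzero by Theorem C(3). □

## 3. Arithmetic prerequisites

### 3.1. The two towers

Let $K=W[1/p]$, let $C$ be a completed algebraic closure of $K$, and let $\chi\colon\mathrm{Gal}_K\to\mathbb Z_p^\times$ be the cyclotomic character. Let $V$ be a $\mathbb Q_p$-vector space with basis $\ell_1,\dots,\ell_n$. Let $\Lambda$ be the lattice spanned by this basis, and put $\Gamma=\mathrm{GL}(\Lambda)$.

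We regard $V$ as the space of linear forms on $\mathbb P^{n-1}_{\mathbb Q_p}$. Drinfeld's space $\mathcal H$ is the locus where no nonzero $\ell\in V$ vanishes. Let $\mathrm{LT}$ be the generic fiber of $\operatorname{Spf}A$.

The Lubin–Tate space at infinite level, $\mathcal M$, is both a $\Gamma$-torsor over $\mathrm{LT}$ and a $G$-torsor over $\mathcal H_K$ [Fal02, SW13]. Thus
$$\mathcal X:=[\mathrm{LT}/G]\cong[\mathcal H_K/\Gamma].$$
A module $L=L(\kappa,\psi)$ defines an invertible $\hat{\mathcal O}^+$-module $\mathcal L^+$ on $\mathcal X$.

We take cohomology in the $v$-topology. For rigid spaces, using the pro-étale topology instead changes $\hat{\mathcal O}^+$-cohomology only by torsion of exponent bounded in terms of the degree, since $\hat{\mathcal O}^+$ is almost acyclic on affinoid perfectoids in both topologies.

Let $\mathbb T$ be the Tate module of the universal formal group. Over $\mathcal M$ it is identified with the dual of $\Lambda$, and the map to $\mathcal H$ is given by the Hodge–Tate line $\omega^{-1}\otimes\hat{\mathcal O}(1)\subset\mathbb T\otimes\hat{\mathcal O}$. Fix a generator $\mathbf t$ of $\mathbb Z_p(1)$. Evaluating $\ell\in V\setminus0$ on $u^{-1}\otimes\mathbf t$ gives an invertible function $x_\ell$ on $\mathcal M_C$, and $x_\ell/x_{\ell'}=\ell/\ell'$.

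There is also a $G$-equivariant isomorphism $\bigwedge^n\mathbb T\cong\mathbb Z_p(1)\otimes\delta$ on $\mathrm{LT}$; see [Wei16] or [BSSW24]. Its sign agrees with our choice of $\delta$, because the center acts on $\mathbb T$ and on $\omega^{-1}$ by the same scalar. Writing $\ell_1^*\wedge\dots\wedge\ell_n^*$ in terms of the generator on the right gives a continuous function $\Delta\colon|\mathcal M_C|\to\mathbb Z_p^\times$.

For $g\in G$, $\gamma\in\Gamma$, and $\sigma\in\mathrm{Gal}_K$, these definitions give
$$\begin{aligned}
gx_\ell&=c_g^{-1}x_\ell,&\gamma x_\ell&=x_{\gamma\ell},&\sigma x_\ell&=\chi(\sigma)x_\ell,\\
g\Delta&=\delta(g)^{-1}\Delta,&\gamma\Delta&=\det(\gamma)^{-1}\Delta,&\sigma\Delta&=\chi(\sigma)^{-1}\Delta.
\end{aligned}\tag{3.1.1}$$

**Proposition 3.1.2.** *For each $i$, the kernel of $H^i(G,L)\to H^i(\mathcal X,\mathcal L^+)$ is killed by a power of $p$ independent of $L$.*

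*Proof.* Let $\epsilon\in H^1(\mathrm{Gal}_K,\mathbb Z_p)$ be the class of the cyclotomic $\mathbb Z_p$-extension. By [BSSW25, Theorem 3.9.4(1)], the classes $1$ and $\epsilon$ define a map of condensed complexes
$$A\oplus A[-1]\to R\Gamma(\mathrm{LT},\hat{\mathcal O}^+)$$
whose cone has cohomology killed by a fixed power of $p$. The same classes define a cosimplicial map
$$C_{\mathrm{cts}}(G^\bullet,L)\oplus C_{\mathrm{cts}}(G^\bullet,L)[-1]\to R\Gamma(\mathrm{LT}\times G^\bullet,\mathcal L^+).$$
The generator $e_L$ identifies its $k$th term with the derived sections of the first map on $G^k$. Hence each cohomology group of the totalized cone is killed by a power of $p$ independent of $L$. □

### 3.2. Pro-étale cohomology of affinoids

**Lemma 3.2.1.** *Let $U$ be a smooth affinoid over $\mathbb Q_p$. For each $j$, the natural map*
$$H^j(U_C,\hat{\mathcal O}^+)\to H^j(U_C,\hat{\mathcal O})\cong\Omega^j(U)\,\hat\otimes\,C(-j)$$
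*has open and bounded image, and its kernel is killed by a power of $p$.*

*Proof.* The isomorphism is [Sch13, Proposition 3.23]. Choose a pro-étale cover of $U_C$ whose Čech nerve consists of affinoid perfectoids. Its Čech complex $B^\bullet$ consists of Banach $\mathcal O(U_C)$-modules. The subcomplex of integral functions almost computes $R\Gamma(U_C,\hat{\mathcal O}^+)$.

Choose a finite free $\mathcal O(U_C)$-module $F$ and a map from $F$ to the cocycles $Z^j$ that is surjective onto $H^j$. Then $F\oplus B^{j-1}\to Z^j$ is surjective, and therefore open. All submodules of $F$ are closed, so the coboundaries are closed in $Z^j$.

The open mapping theorem for $B^{j-1}\to dB^{j-1}$ now bounds the kernel. The quotient topology on $H^j$ is its canonical topology as a finite module, which gives the claim about the image. □

### 3.3. Continuous cohomology of $p$-adic Lie groups

Let $\mathfrak o$ be an associative $\mathbb Z_p$-algebra, free of finite rank $d$. Fix $c\geq2$, and put $\mathfrak h=p^c\mathfrak o$ and $H=1+p^{c+2}\mathfrak o=\exp(p^2\mathfrak h)$. If $M$ is a $p$-complete torsion-free $\mathfrak h$-module, then $H$ acts on $M$ through the exponential series.

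**Lemma 3.3.1.** *There is a natural map $H^i(\mathfrak h,M)\to H^i(H,M)$ whose kernel and cokernel are killed by $p^{2d}$. It commutes with connecting maps and with automorphisms of the pair $(\mathfrak o,M)$.*

*Proof.* Let $\mathcal D$ be the $p$-completed enveloping algebra of $\mathfrak h$, and let $X_1,\dots,X_d$ be a basis of $\mathfrak h$. Then $\mathcal D/p=\mathbb F_p[X_1,\dots,X_d]$ and $H^i(\mathfrak h,M)=\mathrm{Ext}^i_{\mathcal D}(\mathbb Z_p,M)$. Our map is restriction along the homomorphism $\mathbb Z_p[\![H]\!]\to\mathcal D$ given by the exponential.

Filter $\mathbb Z_p[\![H]\!]$ by giving $p$ degree $1$ and $b_i=\exp(p^2X_i)-1$ degree $2$. The associated graded ring is polynomial on the symbols of $p$ and the $b_i$. The Koszul complex on the symbols of the $b_i$ lifts to a filtered free resolution $F_\bullet$ of $\mathbb Z_p$ [Laz65, III.2.3.3, V.2.1.1].

The $k$th filtration step maps into $p^k\mathcal D$, and $b_i\equiv p^2X_i$ modulo $p^3\mathcal D$. So the differential of $\mathcal D\otimes F_\bullet$ has the form $p^2\partial'$, where $\partial'$ reduces modulo $p$ to the Koszul differential on the $X_i$. It follows that $(\mathcal D\otimes F_\bullet,\partial')$ is a free resolution of $\mathbb Z_p$.

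With these resolutions, restriction is multiplication by $p^{2i}$ on cochains of degree $i$. Multiplication by $p^{2(d-i)}$ is a chain map in the other direction, and both composites equal $p^{2d}$. □

### 3.4. A local criterion on the building

Let $\mathcal B$ be the space of homothety classes of norms on $V$, with metric
$$d(\alpha,\beta)=\log_p\sup_{\ell,\ell'\neq0}\frac{\alpha(\ell)\beta(\ell')}{\alpha(\ell')\beta(\ell)}.$$
Let $r\colon\mathcal H\to\mathcal B$ send a point $x$ to the norm $\ell\mapsto|\ell(x)|$. This map is continuous, and it is proper on the Berkovich space. Preimages of closed balls with rational center and radius are affinoid, being cut out by finitely many inequalities between linear forms; see [Dri74, §6].

For $y\in\mathbb R^n$ put $\|\sum a_i\ell_i\|_y=\max|a_i|p^{-y_i}$. Every $\Gamma$-orbit in $\mathcal B$ meets the chamber $\mathcal C=\{y_1\leq\dots\leq y_n\}$.

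Fix $y\in\mathbb R^n$, and let $t$ range over the elements of $\mathbb Z^n$ with $y+t\in\mathcal C$. To study a neighborhood of $y+t$, we use the coordinates $z_i=p^{-t_i}\ell_i$. In these coordinates the following objects are independent of $t$:

* the norm $\|\cdot\|=\|\cdot\|_{y+t}$, and the fiber $Z$ of $r$ over it;
* the order $\mathfrak P=\{X\in\mathrm{End}\,V:\|X\ell\|\leq\|\ell\|\text{ for all }\ell\}$;
* a countable basis $\mathcal U$ of $\mathfrak P^\times$-stable affinoid neighborhoods of $Z$, all of them unions of fibers of $r$.

For $\mathcal U$, take preimages of small closed balls centered at rational points of the open facet containing $y+t$. What varies with $t$ is the lattice $\Lambda$. The stabilizer of $y+t$ in $\Gamma$ is $\Gamma_t=\mathfrak o_t^\times$, where $\mathfrak o_t=\mathfrak P\cap\mathrm{End}\,\Lambda$.

Choose $0<\varepsilon_0<1$ such that distinct values of $\|\cdot\|$ differ by a factor greater than $p^{2\varepsilon_0}$. We assume that $\mathcal U$ has a largest member $U_0$, lying over the ball of radius $\varepsilon_0$ about $y+t$. Distinct $\Gamma$-translates of this ball are disjoint, so $[U_K/\Gamma_t]$ is open in $\mathcal X$ for all $U\in\mathcal U$.

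Call a function $f$ a *principal unit* if $f-1$ is topologically nilpotent. By the choice of $\varepsilon_0$,
$$\ell/\ell'\text{ is a principal unit on }U_0\quad\text{whenever}\quad\|\ell-\ell'\|<\|\ell'\|.\tag{3.4.1}$$

**Definition 3.4.2.** A *system* is a family of $\mathbb Z_p$-modules $M_\iota(U)$, for $U\in\mathcal U$ and $\iota$ in some index set, with restriction maps in $U$. It is *negligible* if for each $U$ there are $U'\subset U$ in $\mathcal U$ and a power of $p$ killing $M_\iota(U)\to M_\iota(U')$ for all $\iota$.

Negligible systems are closed under subobjects, quotients, and extensions. We may therefore use exact sequences and first quadrant spectral sequences modulo negligible systems.

**Proposition 3.4.3.** *Let $\{\mathcal F_\iota\}$ be a family of sheaves of $\mathbb Z_p$-modules on $\mathcal X$. Suppose that, for all $y$ and $i$, the system $H^i([U_K/\Gamma_t],\mathcal F_\iota)$ indexed by $(t,\iota)$ is negligible. Then, for each $i$, one power of $p$ kills all the groups $H^i(\mathcal X,\mathcal F_\iota)$.*

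*Proof.* Fix $i$. For $x\in\mathcal C$, let $\mathcal X(x,\varepsilon)\subset\mathcal X$ be the preimage of the open ball of radius $\varepsilon$ about $x$ in $\Gamma\backslash\mathcal B$. We first prove the following.

(∗) For each $\varepsilon>0$ there are $0<\varepsilon'\leq\varepsilon$ and a power of $p$ that kills restriction from $\mathcal X(x,\varepsilon)$ to $\mathcal X(x,\varepsilon')$ in degrees at most $i$, for all $x$ and $\iota$.

For each $y$, the hypothesis gives a radius $\varepsilon_y<\varepsilon/2$ and a power of $p$ killing restriction from $\mathcal X(y+t,\varepsilon/2)$ to $\mathcal X(y+t,\varepsilon_y)$ for all $t$ and $\iota$. Shrink $\varepsilon_y$ so that every point of $y+\mathbb Z^n$ within $\varepsilon_y$ of $\mathcal C$ lies in $\mathcal C$.

Finitely many of the balls of radius $\varepsilon_y/2$ about the points $y$ cover the torus $\mathbb R^n/(\mathbb R+\mathbb Z^n)$. Let $\varepsilon'$ be the least of their radii. For every $x\in\mathcal C$, one of these $y$ and some $t$ satisfy
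$$\mathcal X(x,\varepsilon')\subset\mathcal X(y+t,\varepsilon_y)\subset\mathcal X(y+t,\varepsilon/2)\subset\mathcal X(x,\varepsilon).$$
This proves (∗).

The Čech spectral sequence of the cover $\{\mathcal X(x,\varepsilon)\}_{x\in\mathcal C}$ gives a filtration $\mathrm{Fil}^\bullet_\varepsilon$ on $H^i(\mathcal X,\mathcal F_\iota)$, with $\mathrm{Fil}^0_\varepsilon=H^i$ and $\mathrm{Fil}^{i+1}_\varepsilon=0$. Apply (∗) to $\varepsilon/2$, choosing $\varepsilon'\leq\varepsilon/4$.

If $\bigcap_k\mathcal X(x_k,\varepsilon')$ is nonempty, then $\mathcal X(x_0,\varepsilon/2)\subset\bigcap_k\mathcal X(x_k,\varepsilon)$. So a fixed power $p^b$ kills the refinement map on the relevant $E_1$-terms. Consequently $p^b\,\mathrm{Fil}^k_\varepsilon\subset\mathrm{Fil}^{k+1}_{\varepsilon'}$. Repeating this $i+1$ times proves the proposition. □

### 3.5. Overview of the proof of Theorem C

Fix $\psi$ of weight $s$. We consider sets $\mathcal K\subset\mathcal Z$ of four kinds.

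* **(I)** $s\notin\mathbb Z$, and $\mathcal K=\mathcal Z$.
* **(II)** $s\in\mathbb Z\setminus\{0,1\}$, and $\mathcal K=\{\kappa:v(\kappa_p-ns)>v_0\}$, where $v_0=\max_{0\leq j\leq n-1}v((n-1)s-j)$. Note that $v_0$ is finite.
* **(III)** $s\in\mathbb Z$, and $\mathcal K=\{ns+\tau\}$ for a torsion element $\tau\in\mathcal Z$ with $(p-1)\tau\neq0$.
* **(IV)** $s\in\mathbb Z$, $\mathcal K=\{ns\}$, and $\psi$ is not the character $\zeta\mapsto\zeta^s$.

**Theorem 3.5.1.** *In each of these cases and for each $i$, one power of $p$ kills $H^i(\mathcal X,\mathcal L^+)$ for all $L=L(\kappa,\psi)$ with $\kappa\in\mathcal K$.*

We will verify the criterion of Proposition 3.4.3 for the sheaves $\mathcal L^+/p^m$. Their local cohomology is controlled by the action of $\Gamma_t\times\mathrm{Gal}_K$ on twisted differential forms. In case (II) the Galois action forces vanishing. In the other cases we use a fixed solvable subgroup $Q$ contained in every $\Gamma_t$.

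Throughout Sections 4 and 5, we fix $y$ and one of the four cases. A bound is *uniform* if it does not depend on $t$ or on $\kappa\in\mathcal K$.

## 4. Line bundles on Drinfeld's symmetric space

### 4.1. A product formula for periods

For an integer $\kappa$, the section $x_\ell^\kappa\psi(\Delta)e_L$ is $G$-invariant by (3.1.1). The next lemma allows us to extend this construction to $p$-adic $\kappa$ and to control its size.

Let $\Sigma_k\subset\Lambda$ be a set of representatives for the primitive vectors of $\Lambda/p^k\Lambda$. It has $(p^n-1)p^{n(k-1)}$ elements.

**Lemma 4.1.1.** *Let $U\subset\mathcal H$ be affinoid, with preimage $\tilde U\subset\mathcal M_C$. For every sufficiently large $k$, there are $f\geq0$ and $c\in K^\times$ such that $c\prod_{\ell\in\Sigma_k}x_\ell^{p^f}$ is a principal unit on $\tilde U$.*

*Proof.* The image of $\tilde U$ in $\mathrm{LT}$ lies in a closed ball $B$. The preimage $\tilde B\subset\mathcal M_C$ of $B$ is a $(\Gamma\times\mathrm{Gal}_K)$-torsor over $B$. It is affinoid perfectoid, and functions of finite level are dense in its coordinate ring [Wei16, §2; SW13, §6.4].

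By quasi-compactness, for large $k$ the ratio $x_\ell/x_{\ell'}$ is a principal unit on $\tilde B$ whenever $\ell$ and $\ell'$ are primitive and congruent modulo $p^k$. Put $\Pi=\prod_{\ell\in\Sigma_k}x_\ell$. By (3.1.1), $h\Pi/\Pi$ is a principal unit for every $h\in\Gamma\times\mathrm{Gal}_K$. Here we use that $p-1$ divides $\#\Sigma_k$.

Approximate $\Pi$ up to a principal unit by a function on a finite Galois cover of $B$. Write the degree of this cover as $p^fm$ with $p\nmid m$, and take the norm down to $B$. Every unit on $B$ is a constant times a principal unit, and principal units have principal $m$th roots. Hence
$$\Pi^{p^fm}=c'\,\upsilon^m$$
with $c'\in K^\times$ and $\upsilon$ a principal unit.

The function $\Psi=\Pi^{p^f}/\upsilon$ satisfies $\Psi^m=c'$. Each $h\Psi/\Psi$ is both a principal unit and an $m$th root of unity, so it equals $1$. Thus $\Psi$ descends to $B$. It is algebraic over $K$ and $B$ is geometrically connected, so $\Psi\in K^\times$. □

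### 4.2. Local generators

Let $V'$ be the span of $z_1,\dots,z_{n-1}$, and put
$$\Lambda'=\{\lambda\in V':\|\lambda\|\leq\|z_n\|\},\qquad\Lambda''=\{\lambda\in V':\|\lambda\|<\|z_n\|\}.$$
Choose a set $\Xi$ of representatives for the $\mathbb F_p$-vector space $\Lambda'/\Lambda''$, and let $q=\#\Xi$. Define
$$w_i=z_i/z_1,\qquad w=w_n,\qquad T=\prod_{\lambda\in\Xi}\frac{z_n+\lambda}{z_1}.$$

Let $Q$ be the group of automorphisms fixing $V'$ pointwise and sending $z_n$ to $\zeta z_n+\lambda$, with $\zeta\in\mathbb Z_p^\times$ and $\lambda\in\Lambda'$. Write $n_\lambda$ for the element with $\zeta=1$, and $h_\zeta$ for the element with $\lambda=0$.

These data are independent of $t$. Since $y+t\in\mathcal C$, the vector $\ell_n$ has the least norm among the $\ell_i$. It follows that $p^{t_n}\Lambda'\subset\Lambda$, and hence that $Q\subset\Gamma_t$ for all $t$. By (3.4.1), for $\gamma\in Q$ the ratio $\gamma T/T$ is $\det(\gamma)^q$ times a principal unit on $U_0$.

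**Proposition 4.2.1.** *For each $t$ and each $\kappa\in\mathcal K$, the line bundle $\mathcal L^+[1/p]$ has a generator $e$ over $U_{0,C}$ with the following properties.*

1. *Its norm $|e|$ with respect to $\mathcal L^+$ is uniformly bounded above and below. Moreover $\mathcal L^+$ is generated, étale locally, by $e$ times a root of a function of the form $c\prod(\ell/\ell')$.*
2. *For $\sigma\in\mathrm{Gal}_K$ we have $\sigma e=\eta(\sigma)e$, where $\eta=\chi^\kappa\cdot(\psi\circ\chi)^{-1}$.*
3. *For $\gamma\in\Gamma_t$ we have $\gamma e/e\in\mathcal O(U_0)^\times$. For $\gamma\in1+p^4\mathfrak o_t$ this ratio is a finite product $\det(\gamma)^{-s}\prod_\ell(\gamma\ell/\ell)^{a_\ell}$, with $a_\ell\in\mathbb Z_p$ independent of $\gamma$.*
4. *There is $a\in\mathbb Z_p$ such that $\gamma e=\psi(\det\gamma)^{-1}(\gamma T/T)^a\,e$ for all $\gamma\in Q$ with $\det\gamma\equiv1\bmod p$.*
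5. *In case (III), $a$ lies in a finite subset of $\mathbb Q\setminus\mathbb Z$ independent of $t$. In case (IV), $a=0$ and the formula in (4) holds on all of $Q$.*

*Proof.* By compactness and (3.4.1), there are $\lambda_1,\dots,\lambda_r\in V'$, independent of $t$, such that every nonzero element of $V'$ agrees with some $\lambda_i$ up to a scalar and a principal unit on $U_0$.

Apply Lemma 4.1.1 to $U_0$, and write each $\ell\in\Sigma_k$ as $\alpha z_n+\lambda'$ with $\lambda'\in V'$. If $\|\lambda'\|>\|\alpha z_n\|$, then $\ell$ agrees with some $\lambda_i$ up to a scalar and a principal unit. Otherwise it agrees in the same sense with $z_n+\lambda$ for a unique $\lambda\in\Xi$.

The primitive vectors of the second kind belonging to a given $\lambda$ form the set
$$\mathbb Z_p^\times\cdot(\ell_n+p^{t_n}\lambda+p^{t_n}\Lambda'').$$
For large $k$, this set has $(p-1)p^{k-1}[p^{t_n}\Lambda'':p^k(\Lambda\cap V')]$ classes modulo $p^k\Lambda$, independently of $\lambda$.

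Put $x=x_{z_1}$. We conclude that there is a principal unit on $\tilde U_0$ of the form
$$\Phi=c\,x^N\,T^b\prod_i(\lambda_i/z_1)^{b_i}.\tag{4.2.2}$$
Here $c\in K^\times$, the integers $b$ and $b_i$ lie between $0$ and $N$, and both $N/(p^n-1)$ and $b/(p-1)$ are powers of $p$.

In cases (I)–(III), write $\kappa=\kappa_0+N\kappa_1$ with $0\leq\kappa_0<N$ an integer and $\kappa_1\in\mathbb Z_p$. Set
$$e=p^{k_0}\,x^{\kappa_0}\,\Phi^{\kappa_1}\,\psi(\Delta)\;T^{\lfloor b\kappa_0/N\rfloor}\prod_i(\lambda_i/z_1)^{\lfloor b_i\kappa_0/N\rfloor}\;e_L,$$
where $k_0$ is an integer to be chosen. By (3.1.1) this section is $G$-invariant, so it descends to $U_{0,C}$.

Since $|\Phi|=1$, the norm $|e|$ is a constant multiple of
$$|T|^{-\{b\kappa_0/N\}}\prod_i|\lambda_i/z_1|^{-\{b_i\kappa_0/N\}},$$
where braces denote fractional parts. Choose $k_0$ so that the constant lies in $[1,p]$. This proves the bound in (1). The other assertion of (1) follows from (4.2.2), and (2)–(4) follow from (3.1.1), with
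$$a=b\kappa_1+\lfloor b\kappa_0/N\rfloor.$$

In case (III) we have $\kappa_1=(ns-\kappa_0)/N$. Therefore
$$a=bns/N-\{b\kappa_0/N\}.$$
This is a rational number of real absolute value at most $n|s|+1$. It lies in $\mathbb Z_p\cap\frac1N\mathbb Z=\frac1{p^n-1}\mathbb Z$, so it takes finitely many values. It is an integer exactly when $p^n-1$ divides $(p-1)(\kappa_0-ns)$. That would mean $(p-1)\tau=0$, which is excluded.

In case (IV) take $e=p^{k_0}x^{ns}\psi(\Delta)e_L$. Since $b/N$ and the $b_i/N$ lie in $[0,1]$, equation (4.2.2) bounds the oscillation of $\log|x|$ uniformly. A suitable $k_0$ gives (1), and the remaining assertions follow from (3.1.1). □

### 4.3. Lattices of differential forms

Give $\Omega^1_{\mathcal H}$ the pointwise norm whose unit ball is spanned by the forms $d\log(\ell/\ell')$. It is $\mathrm{GL}(V)$-invariant. For $U\in\mathcal U$, let
$$M_j(U)\subset\Omega^j(U)\,e$$
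be the set of sections of norm at most $1$ everywhere. This is a lattice in a $\mathbb Q_p$-Banach space, and it is stable under $\Gamma_t$. By Proposition 4.2.1(1), it is commensurable with $\bigoplus_I\mathcal O^+(U)\,dw_I\,e$, with a uniform bound that is also independent of $U$.

Put $\mathfrak h_t=p^4\mathfrak o_t$ and $H_t=1+p^6\mathfrak o_t$.

**Lemma 4.3.1.** *The Lie algebra $\mathfrak h_t$ preserves $M_j(U)$, and $H_t$ acts on $M_j(U)$ through the exponential series.*

*Proof.* For $X\in\mathfrak P$ we have $|X\ell/\ell|\leq p$ on $U_0$. The form $d(X\ell/\ell)$ also has norm at most $p$, since it is either zero or $(X\ell/\ell)\,d\log(X\ell/\ell)$.

Let $\gamma\in1+p^4\mathfrak P\otimes\mathcal O_C$. Then $|\gamma\ell/\ell-1|\leq p^{-3}$ for all $\ell$. So $\gamma$ preserves the fibers of $r$ in $U_0$, and hence preserves $U_C$ and the function $|e|$. It does not increase the norm of forms. The formula in Proposition 4.2.1(3) converges for such $\gamma$ and gives a principal unit.

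Thus, for $X\in\mathfrak h_t$ and $m\in M_j(U)$, the orbit map $\theta\mapsto\exp(\theta X)m$ is analytic on the closed unit disc and has norm at most $1$. Its Taylor coefficients are the $X^km/k!$. Both claims follow. □

**Lemma 4.3.2.** *The systems of discrete $(\Gamma_t\times\mathrm{Gal}_K)$-modules*
$$H^j(U_C,\mathcal L^+/p^m)\qquad\text{and}\qquad M_j(U)/p^m\otimes_{\mathbb Z_p}\mathcal O_C(\eta\chi^{-j})$$
*are connected by equivariant maps whose kernels and cokernels are killed by a power of $p$ independent of $t$, $\kappa$, and $m$. On the right, $\Gamma_t$ acts on the first factor and $\mathrm{Gal}_K$ on the second.*

*Proof.* The sheaves $\mathcal L^+$ and $\hat{\mathcal O}^+e$ are uniformly commensurable. By Lemma 3.2.1, $H^j(U_C,\mathcal L^+)$ therefore has uniformly bounded torsion. Its image in $\Omega^j(U_C)(-j)\,e$ is uniformly commensurable with $M_j(U)\hat\otimes\mathcal O_C$.

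Map both modules to the sum of these two lattices, and reduce modulo $p^m$. Finally, the injection $H^j(U_C,\mathcal L^+)/p^m\to H^j(U_C,\mathcal L^+/p^m)$ has cokernel contained in the torsion of $H^{j+1}(U_C,\mathcal L^+)$. □

## 5. Local vanishing

### 5.1. Reduction to one variable

Let $\xi,\nu\in\mathfrak o_t$ be the endomorphisms that vanish on $V'$ and satisfy $\xi z_n=z_n$ and $\nu z_n=p^hz_1$. Here $p^hz_1$ generates $\Lambda'\cap\mathbb Q_pz_1$. The line $\mathfrak e=p^4\mathbb Z_p\nu$ is a direct summand of $\mathfrak h_t$. It is normalized by $Q$ and by $\xi$, and it does not depend on $t$.

Let $\mathrm{DR}=C^\bullet(\mathfrak e,M_0(U))$ be the Chevalley–Eilenberg complex. Write $\partial=\partial/\partial w$. By Proposition 4.2.1(4), $\mathrm{DR}$ is a lattice in the relative de Rham complex
$$\mathcal O(U)\,e\xrightarrow{\ \nabla(-)\,dw\ }\mathcal O(U)\,e\,dw,\qquad\nabla(fe)=\Big(\partial f+a\frac{\partial T}{T}f\Big)e.\tag{5.1.1}$$
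This identification is equivariant for $Q$ and $\xi$. For $k\in\mathbb Z$, let $\mathrm{DR}(k)$ be the twist of $\mathrm{DR}$ by the character $\det^k$ of $Q$; this adds $k$ to the action of $\xi$.

**Lemma 5.1.2.** *The system of complexes $C^\bullet(\mathfrak h_t,M_j(U))$ has a finite filtration stable under $Q$ and $p^4\xi$. Its graded pieces are uniformly commensurable with shifts of complexes $\mathrm{DR}(k)$. The list of integers $k$ that occur is independent of $t$, $\kappa$, and $U$.*

*Proof.* The Hochschild–Serre filtration for the subalgebra $\mathfrak e$ has graded pieces
$$C^\bullet\big(\mathfrak e,\ M_j(U)\otimes{\textstyle\bigwedge^i}(\mathfrak h_t/\mathfrak e)^\vee\big)[-i].$$
We refine it by filtering the coefficients.

As $\xi$ is an idempotent of $\mathfrak o_t$, the lattice $\mathfrak h_t$ is the sum of eigenspaces of $\operatorname{ad}\xi$, with eigenvalues $-1,0,1$. Filter it by increasing eigenvalue. On the graded piece of eigenvalue $k$, the elements $n_\lambda$ act trivially, $\nu$ acts by zero, and $h_\zeta$ acts by $\zeta^k$. The modules $\bigwedge^i(\mathfrak h_t/\mathfrak e)^\vee$ inherit filtrations of the same kind.

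Next, filter $\Omega^j$ by the submodule of forms not involving $dw$. The forms $dw_I$ give bases of the submodule and of the quotient. The group $Q$ acts on these basis vectors through $1$ and $\det$, respectively, and $\nu$ kills them. Splitting the resulting pieces into rank one pieces gives the filtration. Uniform commensurability follows from the description of $M_j(U)$ in Section 4.3. □

### 5.2. Averaging the de Rham complex

Let $\mathcal O^\dagger=\varinjlim_{U\in\mathcal U}\mathcal O(U)$. For $a\in\mathbb Q\cap\mathbb Z_p$, let $\mathrm{DR}^\dagger_a$ be the complex (5.1.1) with coefficients in $\mathcal O^\dagger$. Here $e$ is a symbol, with $n_\lambda e=(n_\lambda T/T)^ae$. If $a=0$, we also let $h_\zeta$ act, fixing $e$. Put
$$\mu=\sum_{\lambda\in\Xi}n_\lambda.$$

**Lemma 5.2.1.** *If $a\notin\mathbb Z$, then $\mu$ annihilates $H^*(\mathrm{DR}^\dagger_a)$. If $a=0$, then $(h_\zeta-1)\mu$ annihilates it for every $\zeta\in\mathbb Z_p^\times$.*

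*Proof.* We show that $\mu$ acts on cohomology as the trace along the map defined by $T$. Abbreviate the function $\lambda/z_1$ to $\lambda$, and put $\rho=\|z_n\|/\|z_1\|$.

Regard $\mathcal H$ as an open subset of $\mathcal H'\times\mathbb A^1$, where $\mathcal H'$ is the Drinfeld space of $V'$; it is a point if $n=2$. Let $Z'\subset\mathcal H'$ be the fiber over the restricted norm. Over $Z'$ the roots of $T$ have mutual distance $\rho$. Hence $Z$ is the locus over $Z'$ where $|T|=\rho^q$, or equivalently where $|w+\lambda|=\rho$ for all $\lambda\in\Xi$.

It follows that the affinoids
$$\{(x',w):x'\in U',\ \rho_1\leq|T|\leq\rho_2\},\qquad\rho_1<\rho^q<\rho_2,\tag{5.2.2}$$
with $U'$ an affinoid neighborhood of $Z'$, form a neighborhood basis of $Z$. Each is finite flat of degree $q$ over the product of $U'$ with an annulus.

At a point of $Z$, rescale $w$ so that $\rho=1$. The reduction of $T$ is then a separable additive polynomial. Thus $|\partial T|=\rho^{q-1}$ on $Z$. We also have $|T(w+\lambda)-T(w)|<\rho^q$ and $|\partial^kT/k!|\leq\rho^{q-k}$ there.

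Hensel's lemma now gives $\beta_\lambda\in\mathcal O^\dagger$, with $|\beta_\lambda|<\rho$ on $Z$, such that
$$T(w_\lambda)=T(w),\qquad w_\lambda:=w+\lambda+\beta_\lambda.$$
Indeed, the strict inequalities required for convergence persist on a neighborhood of the compact set $Z$. The $w_\lambda$ are the $q$ distinct solutions of this equation.

Let $F=fe$, and put $F_\lambda=f(w_\lambda)e$. Choose $\rho'$ with $\sup_Z|\beta_\lambda|<\rho'<\rho$. Near $Z$, moving $w$ by at most $\rho'$ changes $T$ by a principal unit. Since $a\in\mathbb Z_p$, the Taylor coefficients $\nabla^k(n_\lambda F)/k!$ therefore have norm $O(\rho'^{-k})$ on a neighborhood of $Z$. So both series
$$F_\lambda=\sum_{k\geq0}\frac{\beta_\lambda^k}{k!}\nabla^k(n_\lambda F),\qquad J=\sum_{k\geq0}\frac{\beta_\lambda^{k+1}}{(k+1)!}\nabla^k(n_\lambda F)$$
converge near $Z$. The first identity is Taylor's formula together with $T(w_\lambda)=T(w)$.

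If $\nabla F=0$, the first series gives $F_\lambda=n_\lambda F$. For arbitrary $F$, differentiating the second gives
$$\nabla J\,dw=F_\lambda\,dw_\lambda-n_\lambda(F\,dw).$$
Summing over $\lambda$ shows that $\mu$ agrees on cohomology with the trace, followed by pullback.

Hence every class in the image of $\mu$ is represented by a Laurent series $\sum_kf_kT^ke$ or $\sum_kf_kT^ke\,dT/T$, converging on some neighborhood (5.2.2), with $f_k\in\mathcal O(U')$. The differential sends $T^ke$ to $(k+a)T^ke\,dT/T$.

Since $a$ is rational, $|k+a|^{-1}=O(|k|_\infty+1)$ whenever $k+a\neq0$. We can therefore divide by these numbers after shrinking the annulus. If $a\notin\mathbb Z$, all the classes vanish.

If $a=0$, only $f_0$ and $f_0\,dT/T$ remain. The element $h_\zeta$ fixes the first. It changes the second by $f_0\,d\log\upsilon$ for a principal unit $\upsilon$, and this form is exact. □

**Corollary 5.2.3.** *In cases (III) and (IV), for each $k\in\mathbb Z$ there is $\mu_k\in\mathbb Z_p[Q]$, independent of $t$ and of nonzero augmentation, whose image on the system $H^*(\mathrm{DR}(k))$ is negligible.*

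*Proof.* In case (III) take $\mu_k=\mu$. In case (IV) choose $\zeta$ with $\psi(\zeta)\neq\zeta^k$, and take
$$\mu_k=\big(h_\zeta-\psi(\zeta)^{-1}\zeta^k\big)\mu.$$
By Proposition 4.2.1(5) there are only finitely many values of $a$, so we may fix one. The operators $\nabla$ and $\mu_k$ on $\mathcal O(U)e$ are then independent of $t$. Moreover, the lattices are uniformly commensurable with $\mathcal O^+(U)e$.

Fix $U$. For $U_1\subset U$ in $\mathcal U$, consider the Banach space of pairs $(F,J)\in\mathcal O(U)e\times\mathcal O(U_1)e$ satisfying $\mu_k(F\,dw)=\nabla J\,dw$ on $U_1$. By Lemma 5.2.1, the images of these countably many spaces cover $\mathcal O(U)e$.

By the Baire category and open mapping theorems, one of them maps onto $\mathcal O(U)e$ by an open map. So on one fixed $U_1$ we can choose $J$ with norm bounded by a constant times that of $F$. This proves the claim in degree one.

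In degree zero, apply Baire's theorem to the closed subspaces of $\ker\nabla$ defined by $(\mu_kF)|_{U_1}=0$. □

### 5.3. The cohomology of the stabilizers

**Proposition 5.3.1.** *In cases (I), (III), and (IV), the system $H^i(\Gamma_t,M_j(U))$ indexed by $(t,\kappa)$ is negligible for all $i$ and $j$.*

*Proof.* The index of $H_t$ in $\Gamma_t$ is at most $p^{6n^2}$. By transfer and Lemmas 3.3.1 and 4.3.1, modulo negligible systems we have
$$H^i(\Gamma_t,M_j)\hookrightarrow H^i(H_t,M_j)\cong H^i(\mathfrak h_t,M_j).$$
These maps are $Q$-equivariant, and $Q$ acts trivially on the first term.

Consider cases (III) and (IV). Multiply the elements $\mu_k$ of Corollary 5.2.3 in the order given by the filtration of Lemma 5.1.2. The product annihilates $H^i(\mathfrak h_t,M_j)$ modulo negligible systems. On $H^i(\Gamma_t,M_j)$ it acts by its augmentation, which is a fixed nonzero element of $\mathbb Z_p$. This proves the claim.

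Now consider case (I). By Proposition 4.2.1(4), the action of $\xi$ on (5.1.1) is given by
$$(\xi+s)F=w\nabla F,\qquad(\xi+s)(F\,dw)=\nabla(wF)\,dw.$$
So $F\,dw\mapsto wF$ is a uniformly bounded null-homotopy of $\xi+s$. Consequently $p^4(\xi+s-k)$ annihilates $H^*(\mathrm{DR}(k))$ modulo negligible systems.

The product of these operators over the filtration of Lemma 5.1.2 then annihilates $H^i(\mathfrak h_t,M_j)$ modulo negligible systems. But $p^4\xi\in\mathfrak h_t$ acts by zero on Lie algebra cohomology. The product therefore acts as the scalar $\prod p^4(s-k)$, which is nonzero because $s\notin\mathbb Z$. □

*Proof of Theorem 3.5.1.* We show that $H^i([U_K/\Gamma_t],\mathcal L^+/p^m)$ is negligible as a system indexed by $(t,\kappa,m)$. The space $U_C$ is quasi-compact and quasi-separated, and $\mathcal L^+$ is étale locally free. So there is a Hochschild–Serre spectral sequence with discrete coefficients,
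$$H^i\big(\Gamma_t\times\mathrm{Gal}_K,\ H^j(U_C,\mathcal L^+/p^m)\big)\Longrightarrow H^{i+j}([U_K/\Gamma_t],\mathcal L^+/p^m).$$
By Lemma 4.3.2 we may replace the coefficients by
$$M_j(U)/p^m\otimes\mathcal O_C(\eta\chi^{-j})/p^m,\qquad0\leq j\leq n-1.$$
Both factors are free over $\mathbb Z/p^m$.

As a $\Gamma_t$-module, this tensor product is a direct sum of copies of $M_j(U)/p^m$. In cases (I), (III), and (IV), its $\Gamma_t$-cohomology is negligible by Proposition 5.3.1. The same then holds for the cohomology of the product group.

As a Galois module, it is a direct sum of copies of $\mathcal O_C(\eta\chi^{-j})/p^m$. In case (II), restrict to $K'=K(\mu_{p^3})$, where $\eta\chi^{-j}=\chi^k$ with $k=\kappa_p-s-j$. The definition of $\mathcal K$ gives
$$v(k)=v((n-1)s-j)\leq v_0.$$
Modulo $p^m$, we may replace $k$ by a nonzero integer of the same valuation.

For a nonzero integer $k$, the groups $H^*(\mathrm{Gal}_{K'},\mathcal O_C(k))$ are killed by $p^{M+v(k)}$, with $M$ depending only on $K'$ [BSSW25, Theorem 4.0.5]. This gives a bound independent of $t$, $\kappa$, and $m$. Transfer from $K'$ to $K$ completes case (II).

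Proposition 3.4.3 now bounds the exponent of $H^i(\mathcal X,\mathcal L^+/p^m)$ independently of $\kappa$ and $m$. Since $\mathcal L^+=R\varprojlim_m\mathcal L^+/p^m$, the Milnor sequence gives the theorem. □

## 6. Proof of Theorem C

### 6.1. The vanishing statements

It suffices to bound $H^i(G,L)$ for each $i$ separately. Indeed, $G$ has an open subgroup of finite cohomological dimension, whose index kills the cohomology in all large degrees. Furthermore, $R\Gamma(\mathbb G_n,L)$ is the fiber of $\mathrm{Frob}-1$ on $R\Gamma(G,L)$.

By Proposition 3.1.2 and Theorem 3.5.1, we have such bounds, uniform over $\mathcal K$, in each of the cases (I)–(IV).

*Proof of Theorem C(1).* If $s\notin\mathbb Z$, this is case (I). If $s\in\mathbb Z\setminus\{0,1\}$, case (II) covers the $\kappa$ with $v(\kappa_p-ns)>v_0$. For the remaining $\kappa$, Lemma 2.1.1 gives the bound $p^{3+v_0}$. □

*Proof of Theorem C(2).* By part (1) and Lemma 2.1.1, we may assume that $s\in\{0,1\}$ and that $\kappa=ns+\tau$ with $\tau$ torsion. If $(p-1)\tau\neq0$, we are in case (III).

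Otherwise $\tau$ is a multiple of $(p^n-1)/(p-1)$ in $\mathbb Z/(p^n-1)$. The norm of the residue of $c_g$ from $\mathbb F_{p^n}$ to $\mathbb F_p$ is the residue of $\delta(g)^{-1}$. So $c_g^\tau$ is a power of the Teichmüller lift of $\delta(g)$. Absorbing this character into $\psi$, we may assume that $\tau=0$.

If $\psi(\zeta)=\zeta^s$ for all $\zeta$, then $L$ is $A$ or $\Omega^{n-1}$. If not, we are in case (IV). □

### 6.2. The canonical module

*Proof of Theorem C(3).* The group $H^0(\mathbb G_n,A)$ contains $\mathbb Z_p$. For the second assertion, let $\alpha\in H^1(\mathbb G_n,\Omega^1_{A/W})$ be the class of $g\mapsto d\log c_g$. We show that $\alpha^{n-1}$ is not torsion.

The Gross–Hopkins period map $\mathrm{LT}\to\mathbb P^{n-1}_K$ is étale and $G$-equivariant, where $G$ acts on the target through $D\otimes K\cong M_n(K)$. It pulls $\mathcal O(1)$ back to $\omega^{-1}$ [HG94]. It therefore identifies a small polydisc $B$ about the origin with a polydisc about a point $o$. Choose homogeneous coordinates $Y_0,\dots,Y_{n-1}$ with $o=[1:0:\dots:0]$.

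For large $c$, Lemma 3.3.1 applies to $\mathfrak o=\mathcal O_D$ and lattices in the spaces $\Omega^j(B)$. After inverting $p$, it gives maps
$$H^j(\mathbb G_n,\Omega^j_{A/W})[1/p]\to H^j(\mathfrak{gl}_n(K),\Omega^j(B)).$$
The class $\alpha$ is, up to sign, that of the extension of $\mathcal O$ by $\Omega^1$ given by the torsor of connections on $\omega$. Multiplication by $\alpha$ is induced by the associated connecting maps. So $\alpha^{n-1}$ is sent, up to sign, to the $(n-1)$st power of the Lie algebra cocycle
$$X\mapsto d(XY_0/Y_0).$$

Let $\mathfrak n\subset\mathfrak{gl}_n(K)$ be the abelian subalgebra of elements with $XY_0=\sum_{i\geq1}a_iY_i$ and $XY_i=0$ for $i\geq1$. Its vector fields vanish to second order at $o$. Evaluation at $o$ is therefore $\mathfrak n$-equivariant, for the trivial action on the fibers $\Omega^j_o$.

Under restriction to $\mathfrak n$ and evaluation at $o$, our cocycle becomes the isomorphism
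$$\mathfrak n\to\Omega^1_o,\qquad X\mapsto\sum_ia_i\,d(Y_i/Y_0).$$
Its $(n-1)$st power is nonzero in
$$H^{n-1}(\mathfrak n,\Omega^{n-1}_o)=\mathrm{Hom}\big({\textstyle\bigwedge^{n-1}}\mathfrak n,\ \Omega^{n-1}_o\big).$$
Hence $\alpha^{n-1}$ is not torsion. □

Theorems A and B now follow from Section 2.2.
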